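# The stable cohomology of moduli spaces of sheaves on an algebraic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every smooth complex projective surface, in every rank and for every polarization, the rational cohomology of the moduli space of stable sheaves is freely generated by tautological classes in degrees up to a constant times $\sqrt{c_2}$. This proves the Coskun–Woolf conjecture that the Betti numbers stabilize to those of the rank one moduli space. We deduce the Atiyah–Jones conjecture in rational homology for all algebraic surfaces and all ranks.

## 1. Introduction

Let $X$ be a smooth connected complex projective surface, $H$ an ample divisor, $L$ a line bundle and $r\ge2$. Let $\overline M_n$ be the moduli space of Gieseker semistable sheaves of rank $r$, determinant $L$ and $c_2=n$. Let
$$M_n^\circ\subset M_n\subset M_n^s\subset\overline M_n$$
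be the open sets of slope stable vector bundles, slope stable sheaves, and Gieseker stable sheaves. All cohomology has rational coefficients.

### Previous results

Göttsche [Gö] computed the Betti numbers in rank one, where the moduli space is the Hilbert scheme $X^{[n]}$. Yoshioka [Y1] treated rank two on ruled surfaces, and Mozgovoy [Mo] treated all ranks on ruled surfaces. Two conjectures predict what happens on an arbitrary surface.

**The Coskun–Woolf conjecture** [CW] says that each Betti number of the moduli space stabilizes as $n\to\infty$, and that the limit is the same as in rank one.

- Using Mozgovoy's formula and wall-crossing, Coskun and Woolf proved it for rational surfaces with $K_X\cdot H<0$, when semistable sheaves are stable. Mandal [Man] gave effective bounds on $\mathbb P^2$.
- It is known in cases where the moduli space can be compared directly with a Hilbert scheme, notably for smooth moduli spaces on K3 and abelian surfaces (see [Y2, CW]). For generation by tautological classes on Poisson surfaces, see Markman [Mar].
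- On an arbitrary surface, the known cases were $b_0$ (Gieseker–Li [GL], O'Grady [OG]) and, in rank two, $b_1$ and $b_2$ (J. Li [Li2]). Recently Piskunov [Pi] computed $b_1$ and $b_2$ for a class of moduli spaces on bielliptic surfaces.

**The Atiyah–Jones conjecture** [AJ], generalized to four-manifolds, says that the instanton moduli space approximates the space of all connections modulo gauge, in a range of degrees growing with the charge. Taubes [Ta] proved a version in the direct limit. The conjecture is known for $S^4$ [BHMM], ruled surfaces [HM] and rational surfaces [Ga]. The survey [BGR] lists all other cases as open.

### New results

Let $\Lambda$ be the free graded-commutative $\mathbb Q$-algebra on symbols $c_k(\gamma)$ of degree $2k-4+\deg\gamma$. Here $k\ge2$, $\gamma$ runs through a homogeneous basis of $H^*(X)$, and the degree zero symbol $c_2(1)$ is omitted. We extend the notation linearly in $\gamma$. The Poincaré series of $\Lambda$ is
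$$P(\Lambda)=\prod_{m\ge1}\frac{(1+z^{2m-1})^{b_1(X)}(1+z^{2m+1})^{b_1(X)}}{(1-z^{2m})^{b_2(X)+1}(1-z^{2m+2})}.$$
Let $\Lambda_r\subset\Lambda$ be the subalgebra generated by the symbols with $k\le r$.

A flat family $\mathcal E$ on $S\times X$ defines the *tautological map*
$$\Lambda\to H^*(S),\qquad c_k(\gamma)\mapsto\int_X c_k(\mathcal E)\,\gamma .$$
It is defined for $M_n^s$, because a universal sheaf exists on a $\mu_r$-gerbe over $M_n^s$.

**Theorem 1.1.** *There is a constant $A=A(X,H,r,L)$ such that the following hold for all $i\ge0$ and $n\ge A(i+1)^2$.*

*(a) The tautological map $\Lambda^i\to H^i(M_n)$ is an isomorphism.*

*(b) The groups $H^i(M_n^s)$, $IH^i(\overline M_n)$ and $H^i(X^{[n]})$ are isomorphic to $\Lambda^i$. So is $H^i$ of the stack of Gieseker semistable, or of slope semistable, sheaves with determinant $L$.*

*(c) If one fixes $c_1\in H^2(X,\mathbb Z)$ instead of the determinant, then $H^i(M_n)$, $H^i(M_n^s)$ and $IH^i(\overline M_n)$ are isomorphic to $H^i(X^{[n]}\times\operatorname{Pic}^0X)$.*

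This proves the Coskun–Woolf conjecture for $\overline M_n$ whenever semistable sheaves are stable, even if $\overline M_n$ is singular. When there are strictly semistable sheaves, it proves the conjecture for intersection cohomology, for the stable locus and for the stack. Some such reading is necessary: the ordinary Betti numbers of the coarse space can then be different (Remark 5.3).

For the second theorem, fix a Kähler metric in the class $H$ and a smooth Hermitian bundle with invariants $(r,c_1(L),n)$. Let $\mathcal B_n^*$ be the space of irreducible unitary connections on it that induce the Hermitian–Einstein connection on $L$, modulo gauge transformations of determinant one. Donaldson's theorem identifies $M_n^\circ$ with the subspace of projectively anti-self-dual connections. For $L=\mathcal O_X$ these are the irreducible $SU(r)$-instantons of charge $n$.

**Theorem 1.2.** *There is a constant $A=A(X,H,r,L)$ such that, for $n\ge A(i+1)^2$, the tautological map $\Lambda_r^i\to H^i(M_n^\circ)$ is an isomorphism. In the same range, the inclusion $M_n^\circ\subset\mathcal B_n^*$ induces an isomorphism on $H_i(-,\mathbb Q)$.*

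We make no claim about torsion or homotopy groups, and we do not expect the quadratic range to be optimal.

### Method

The main step (§4) is a Lefschetz theorem for the boundary: a class of low degree on $M_n$ is determined by its restriction to the sheaves that are not locally free. Its proof turns O'Grady's argument that large complete subvarieties meet the boundary [OG] into a cohomological statement. The use of Lefschetz theorems together with restriction to a curve goes back to Li [Li2].

The boundary is built from $M_{n-1}$ by a Hecke correspondence (§3), so we can argue by induction on $n$. For small $n$ there may be non-tautological classes. We therefore run the induction only for classes that extend to a stack of sheaves of bounded instability. For small $n$ these classes are tautological, by degeneration to split sheaves. For large $n$ every class extends (§5). In §6 we pass to vector bundles by a Koszul complex.

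## 2. Preliminaries

We may assume that $H$ is very ample. The letter $A$ denotes a positive constant depending only on $(X,H,r,L)$, whose value may increase from one occurrence to the next. Cohomology of a quotient stack means equivariant cohomology. Symmetric and exterior powers of graded spaces follow the Koszul sign rule.

### 2.1. A depth lemma

Say that a scheme has *virtual dimension $\ge v$* if it is locally cut out, in a smooth variety of some dimension $N$, by at most $N-v$ equations. For a stack we ask that a smooth atlas of relative dimension $\delta$ have virtual dimension $\ge v+\delta$.

**Lemma 2.1.** *Let $Y$ be of finite type and of virtual dimension $\ge v$.*

*(a) If $B\subset Y$ is closed, then $H^j(Y)\to H^j(Y\setminus B)$ is an isomorphism for $j\le v-\dim B-2$.*

*(b) If $Y$ is a separated scheme covered by $s$ affine open sets, then $H^j_c(Y)=0$ for $j\le v-s$.*

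*Proof.* Restriction to the zero set of one function has perverse amplitude $[-1,0]$ [BBD, 4.1.10]. Hence $\mathbb Q_Y[v]\in{}^pD^{\ge0}$.

For $\iota:B\to Y$ we get $\iota^!\mathbb Q_Y[v]\in{}^pD^{\ge0}$, so $\iota^!\mathbb Q_Y$ lies in ordinary degrees $\ge v-\dim B$. This assertion is local in the smooth topology, so it also holds for stacks. It implies (a).

By Artin vanishing [BBD, §4.1], $H^j_c(U)=0$ for $j<v$ and every affine open $U\subset Y$. The Mayer–Vietoris spectral sequence gives (b). ∎

### 2.2. Stacks of sheaves

Let $\mathfrak M_n$ be the stack of torsion-free sheaves $E$ of rank $r$ with $c_2(E)=n$, equipped with an isomorphism $\det E\cong L$. Deformation theory [HL, §4.5] shows that it has virtual dimension at least
$$d_n=2rn-(r-1)L^2-(r^2-1)\chi(\mathcal O_X).$$
For $b\in\mathbb R$, let $\mathfrak M_n^b\subset\mathfrak M_n$ be the open substack defined by
$$\mu(F)<\mu(E)+b\quad\text{for all }F\subset E\text{ with }0<\operatorname{rk}F<r .$$
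It is a quotient stack of finite type [HL, §3.3]. The condition depends only on $E^{\vee\vee}$. The stack $\mathcal M_n:=\mathfrak M_n^0$ is a $\mu_r$-gerbe over $M_n$, and we identify their cohomology.

We use the following known results.

**(F1)** (Le Potier–Simpson bound and the tensor product theorem [HL, §§3.1, 3.3].) For torsion-free sheaves $F,G$ of rank at most $r^2$,
$$\hom(F,G)\le A\bigl(1+\max\{0,\mu_{\max}(G)-\mu_{\min}(F)\}\bigr)^2 .$$

**(F2)** ([OG], [GL], [HL, §§9.3–9.4].) For $n\ge A$, the space $\overline M_n$ is irreducible of dimension $d_n$, and the singular locus of $M_n$ has codimension at least $n/A$.

**(F3)** ([HL, Theorem 6.A.1].) The scheme of length $\ell$ quotients of a rank $r$ vector bundle on $X$ has dimension $(r+1)\ell$.

**(F4)** (Le Potier, Li [Li1]; see [HL, §§8.1–8.2].) A power of the determinant line bundle $\mathcal L_1$ on $\overline M_n$ is globally generated and defines the morphism to the Donaldson–Uhlenbeck space. Slope stable sheaves with the same image have isomorphic double duals. By Grothendieck–Riemann–Roch, $c_1(\mathcal L_1)|_{M_n}$ is a positive multiple of the tautological class $c_2(H)$.

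**(F5)** The ring $H^*(X^{[N]})$ is generated by the Künneth components of the Chern character of the universal ideal sheaf [LQW]. Göttsche's formula [Gö] gives $b_j(X^{[N]})=\dim\Lambda^j$ for $j\le N$.

By (F2) and Lemma 2.1(a), for $n\ge A(j+1)$ and every open $U\subset M_n$ we have
$$H^j(U)\cong H^j(U_{\rm smooth})\cong H^{BM}_{2d_n-j}(U).\tag{2.1}$$
The composite is cap product with the fundamental class.

The next estimate is of a standard type (compare [HL, §9.1]). We need its dependence on $b$.

**Lemma 2.2.** *Let $b\ge1$. Then $\mathfrak M_n^b$ is empty for $n<-Ab^2$, and*
$$\dim\mathfrak M_n^b\le 2rn+Ab^2,\qquad \dim(\mathfrak M_n^b\setminus\mathfrak M_n^{-b})\le(2r-1)n+Ab^2 .$$

*Proof.* It suffices to bound dimensions in the stack of all coherent sheaves, since the map from $\mathfrak M_n$ to that stack has fibres of dimension at most one. For $F$ of rank $\rho>0$ put $\delta(F)=c_1(F)^2/2\rho^2-\operatorname{ch}_2(F)/\rho$. Then
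$$\chi(F,F)=\rho^2\bigl(\chi(\mathcal O_X)-2\delta(F)\bigr),\qquad r\delta(E)=n-\tfrac{r-1}{2r}L^2\quad(E\in\mathfrak M_n).$$

Let $E\in\mathfrak M_n^b$. Its Harder–Narasimhan slopes are within $Ab$ of $\mu(E)$. By (F1) and Serre duality, $\hom(E,E)$ and $\operatorname{ext}^2(E,E)$ are at most $Ab^2$. Hence $\delta(E)\ge-Ab^2$, and the dimension of the stack at $E$ is at most
$$\operatorname{ext}^1(E,E)-\hom(E,E)\le-\chi(E,E)+Ab^2.$$
This proves the first two assertions.

If moreover $E\notin\mathfrak M_n^{-b}$, there is an exact sequence $0\to F_1\to E\to F_2\to0$ of torsion-free sheaves of positive ranks $r_1,r_2$, with $|\mu(F_1)-\mu(E)|\le b$. All Harder–Narasimhan slopes of $F_1$ and $F_2$ are within $Ab$ of $\mu(E)$. So the preceding estimates apply to $F_1$ and $F_2$, and $\operatorname{ext}^2(F_2,F_1)\le Ab^2$. For fixed numerical invariants, the stack of such extensions therefore has dimension at most
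$$-\chi(F_1,F_1)-\chi(F_2,F_2)-\chi(F_2,F_1)+Ab^2=-\chi(E,E)+\chi(F_1,F_2)+Ab^2 .$$

Put $\delta_s=\delta(F_s)\ge-Ab^2$ and $\zeta=c_1(F_2)/r_2-c_1(F_1)/r_1$. Riemann–Roch gives
$$-\chi(F_1,F_2)=r\delta(E)+r_1(r_2-1)\delta_1+r_2(r_1-1)\delta_2+\frac{r_1r_2}{2}\Bigl(\zeta K_X-\frac{r-1}{r}\zeta^2-2\chi(\mathcal O_X)\Bigr).$$
Since $|\zeta H|\le Ab$, the Hodge index theorem bounds the last bracket below by $-Ab^2$. Thus $-\chi(F_1,F_2)\ge n-Ab^2$, which proves the last assertion. ∎

Lemmas 2.1(a) and 2.2 give the following.

**Corollary 2.3.** *Let $b\ge1$, and let $\mathfrak U$ be an open substack with $\mathcal M_n\subset\mathfrak U\subset\mathfrak M_n^b$. Then $H^j(\mathfrak U)\to H^j(\mathcal M_n)$ is an isomorphism for $j\le n-Ab^2$.*

### 2.3. There are no relations in low degree

Let $L_1,L_2$ be line bundles with $L_1^{r-1}\otimes L_2\cong L$. Consider the family of split sheaves
$$L_1^{\oplus(r-1)}\oplus(I_Z\otimes L_2),\qquad Z\in X^{[N]}.\tag{2.2}$$
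The Künneth components of its Chern classes generate the same algebra as those of the Chern character of the universal ideal sheaf. By (F5), its tautological map $\Lambda\to H^*(X^{[N]})$ is surjective, and bijective in degrees $\le N$.

**Proposition 2.4.** *The map $\Lambda^j\to H^j(\mathcal M_n)$ is injective for $j\le n-A$.*

*Proof.* Take $L_1=\mathcal O_X$, $L_2=L$ and $N=n$ in (2.2). This gives a morphism $X^{[n]}\to\mathfrak M_n^{b}$ for some $b\ge1$ independent of $n$. So $\Lambda^j\to H^j(\mathfrak M_n^b)$ is injective for $j\le n$. Now apply Corollary 2.3. ∎

## 3. Hecke correspondences

Let $\mathfrak Z_n^b$ be the stack of triples $(E\subset E',x)$ with $E\in\mathfrak M_n^b$, $E'\in\mathfrak M_{n-1}^b$ and $E'/E\cong\mathbb C_x$. Write $\pi$ and $\pi'$ for the maps that remember $E$ and $E'$ respectively. Put $\mathcal Z_n=\mathfrak Z_n^0$.

On $\mathfrak M_n^b\times X$ choose a resolution of the universal sheaf by vector bundles,
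$$0\to\mathcal P_1\xrightarrow{\ \phi\ }\mathcal P_0\to\mathcal E\to0 .$$
A subsheaf of $E$ of colength one at $x$ is a hyperplane in $\mathcal P_0(x)$ containing the image of $\phi(x)$. A torsion-free extension of $\mathbb C_x$ by $E$ is given by a line in $\operatorname{Ext}^1(\mathbb C_x,E)\cong\ker\phi(x)\otimes K_X^{-1}$. These descriptions hold in families (see [Ne, §2]). Thus, over $\mathfrak M_n^b\times X$,
$$\mathfrak Z_{n+1}^b=\{\text{hyperplanes containing }\operatorname{im}\phi\},\qquad \mathfrak Z_n^b=\{\text{lines in }\ker\phi\}.\tag{3.1}$$
In particular $\pi$ and $\pi'$ are projective. The image of $\pi$ is the locus of sheaves that are not locally free.

Define graded vector spaces
$$W=H^*(X\times\mathbb P^{r-1}),\qquad V=H^*(X)[\eta],\quad\deg\eta=2 .$$
They satisfy $V\cong W\oplus\eta^rV$.

The following is a sheaf-theoretic form of the projectivization formula (compare [Ji]).

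**Lemma 3.1.** *In the derived category of $\mathfrak M_n^b$,*
$$R\pi'_*\mathbb Q_{\mathfrak Z_{n+1}^b}\cong(W\otimes\mathbb Q)\oplus R\pi_*\mathbb Q_{\mathfrak Z_n^b}[-2r].$$

*Proof.* We may assume $N=\operatorname{rk}\mathcal P_1\ge1$. The group $GL_N\times GL_{N+r}$ acts on $\operatorname{Hom}(\mathbb C^N,\mathbb C^{N+r})$ with connected stabilizers. The orbit $O_a$ of maps with $a$-dimensional kernel has codimension $a(a+r)$.

Let $q'$ and $q$ be the universal versions of the two constructions in (3.1). Their sources are smooth, and their fibres over $O_a$ are $\mathbb P^{a+r-1}$ and $\mathbb P^{a-1}$. The map $q$ is a small resolution of $\overline{O_1}$, because $a(a+r)-(r+1)>2(a-1)$ for $a\ge2$. So $Rq_*\mathbb Q$ is a shift of the intersection complex of $\overline{O_1}$.

By the equivariant decomposition theorem, $Rq'_*\mathbb Q$ is a sum of shifted intersection complexes of orbit closures. Its stalks on $O_0$ and $O_1$ show that it contains
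$$\bigl(H^*(\mathbb P^{r-1})\otimes\mathbb Q\bigr)\oplus Rq_*\mathbb Q[-2r]$$
as a summand. This summand has stalks of total dimension $r+a$ on $O_a$, so there are no other summands. Pull back to $\mathfrak M_n^b\times X$ by proper base change, and push forward along $X$. ∎

By (3.1), $\mathfrak Z_n^b$ is the zero locus of a section of $\mathcal P_0\otimes\mathcal O(1)$ on the bundle of lines $\mathbb P(\mathcal P_1)$. On this locus $\mathcal O(-1)\cong(E'/E)\otimes K_X$, independently of the resolution. Sending $\eta$ to $c_1(\mathcal O(1))$ defines a ring map $V\to H^*(\mathfrak Z_n^b)$.

Define a Gysin map $\pi_!$ of degree $2(r-1)$ as follows: multiply by the localized Euler class of that section, then integrate along the smooth proper map $\mathbb P(\mathcal P_1)\to\mathfrak M_n^b$. This requires no smoothness of the base. The map $\pi_!$ is linear over the cohomology of the base and commutes with base change. The formula for Segre classes gives
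$$\pi_!(\gamma\eta^k)=\int_Xc_{r+1+k}(\mathcal P_0-\mathcal P_1)\,\gamma=c_{r+1+k}(\gamma).$$
So on $V$ it is given by the linear map $\kappa:V\to\Lambda$, $\kappa(\gamma\eta^k)=c_{r+1+k}(\gamma)$. Note that
$$\Lambda=\Lambda_r\otimes\operatorname{Sym}(\kappa V).\tag{3.2}$$

Let $\mathcal Z_n^{(a)}$ be the $a$-th fibre power of $\pi:\mathcal Z_n\to\mathcal M_n$, and let $\pi_!^{(a)}$ be the iterated Gysin map to $\mathcal M_n$. Regard $\bigwedge^aV$ as the sign-isotypic part of $V^{\otimes a}$. We obtain maps
$$\Psi_a:\Lambda\otimes\textstyle\bigwedge^aV\to H^*(\mathcal Z_n^{(a)}).$$

**Lemma 3.2.** *Let $u\in\Lambda\otimes\bigwedge^aV$ be nonzero and homogeneous of degree $\le k$. Then there is a class $w$ on $\mathcal Z_n^{(a)}$ such that $\pi_!^{(a)}(\Psi_a(u)w)$ is the image of a nonzero element of $\Lambda$ of degree at most $A(a+1)(a+k+1)$. In particular, $\Psi_a$ is injective in degrees $\le k$ if $n\ge A(a+1)(a+k+1)$.*

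*Proof.* Take
$$w=\prod_{s<t}(\eta_s-\eta_t)\prod_{s=1}^a\eta_s^k .$$
This is an antisymmetric nonzerodivisor in $V^{\otimes a}$. Hence $uw$ is a nonzero element of
$$\Lambda^{\le k}\otimes\bigl((\eta^kV)^{\otimes a}\bigr)^{S_a}\cong\Lambda^{\le k}\otimes\operatorname{Sym}^a(\eta^kV).$$
The Gysin map sends $\lambda\otimes v_1\otimes\dots\otimes v_a$ to $\lambda\,\kappa(v_1)\cdots\kappa(v_a)$. As a map to $\Lambda$, this is injective on the displayed space, because $\kappa$ sends a basis of $\eta^kV$ to distinct free generators of degree $>k$. The result has degree at most $k+a(a-1)+2a(k+r-1)$. The last assertion follows from Proposition 2.4. ∎

## 4. A Lefschetz theorem for the boundary

**Theorem 4.1.** *For $n\ge A(i+1)$, the map $\pi^*:H^i(\mathcal M_n)\to H^i(\mathcal Z_n)$ is injective.*

We first need a vanishing statement on a curve. The degree of a coherent sheaf $G$ on a curve of genus $g$ is $\chi(G)+(g-1)\operatorname{rk}G$.

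**Lemma 4.2.** *Let $C$ be a smooth projective curve of genus $g$, let $x\in C$, and let $G$ be a coherent sheaf of rank $r$ on $C$ that is locally free at $x$. Let $Q^\circ$ be the open subset of the Quot scheme parametrizing subsheaves $B\subset G$ of rank one and degree $\beta$ such that $G/B$ is locally free at $x$. Put*
$$v=\deg G-r\beta-(r-1)(g-1).$$
*Then $H^j_c(Q^\circ)=0$ for $j\le v-r$.*

*Proof.* First suppose that $G$ is locally free. Choose a line bundle $N$ of large degree and an injection $G\subset N^{\oplus r}$ that is an isomorphism at $x$.

Let $\mathcal R$ be the vector bundle on $\operatorname{Pic}^\beta C$ with fibres $H^0(N\otimes B^{-1})$, formed with a Poincaré bundle normalized at $x$. Its dual is ample (Fulton–Lazarsfeld; see [ACGH, VII.2]). Hence $\mathcal O(1)$ is ample on the bundle of lines $\mathbb P(\mathcal R^{\oplus r})$. This smooth variety parametrizes the invertible subsheaves of $N^{\oplus r}$ of degree $\beta$, and has dimension $g-1+r(\deg N-\beta+1-g)$.

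The condition $B\subset G$ says that $B\to N^{\oplus r}/G$ vanishes. Locally this is $r\deg N-\deg G$ equations. So the Quot scheme of $G$ is a closed subscheme of virtual dimension $\ge v$.

Evaluation at $x$ gives $r$ sections of $\mathcal O(1)$, and $Q^\circ$ is the locus in the Quot scheme where they do not all vanish. Thus $Q^\circ$ is a union of $r$ affine open sets, and Lemma 2.1(b) applies.

In general, stratify $Q^\circ$ by the length $t$ of $\tau=B\cap G_{\rm tors}$. On each reduced stratum, $B\mapsto\tau$ is a morphism to a Grassmannian of $H^0(G_{\rm tors})$. The fibre over $\tau$ parametrizes invertible subsheaves of degree $\beta-t$ in
$$G/\tau\cong(G/G_{\rm tors})\oplus(G_{\rm tors}/\tau),$$
with the same condition at $x$. This fibre is a vector bundle of rank $t'=\operatorname{length}(G_{\rm tors}/\tau)$ over the corresponding space for $G/G_{\rm tors}$. By the first case, its compactly supported cohomology vanishes in degrees up to
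$$\bigl(v+(r-1)t-t'\bigr)-r+2t'\ \ge\ v-r .$$
The Leray spectral sequence with compact supports and the exact sequences of the stratification finish the proof. ∎

*Proof of Theorem 4.1.* Let $\alpha\in H^i(M_n)$ satisfy $\pi^*\alpha=0$.

**Step 1: a curve.** Let $C\in|mH|$ be a smooth curve, of genus $g$. Put
$$\beta_0=\frac{L\cdot C}{r}+\frac{r-2}{r-1}\,g,\qquad v(\beta)=L\cdot C-r\beta+(r-1)(C^2-g+1).$$
For $\beta\le\beta_0$ we have
$$v(\beta)\ge\frac{g}{r-1}+(r-1)(C^2-2g).$$
The genus grows quadratically in $m$, while $C^2-2g=-K_X\cdot C-2$ is at most linear in $m$. So we can choose $m$ with $m^2\le A(i+1)$, $g\ge2$ and
$$v(\beta)\ge i+r\quad\text{for all }\beta\le\beta_0.\tag{4.1}$$
Put $e=C\cdot H$ and $D=i+r^2g$. Both $e^2$ and $D$ are at most $A(i+1)$.

**Step 2: a complete test variety.** Embed $\overline M_n$ in a projective space, and let $T$ be its intersection with a general linear space of codimension $d_n-D$. We claim that for $n\ge A(i+1)$:

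1. $T$ is a smooth projective variety of dimension $D$, contained in the smooth locus of $M_n$, and all its points lie in $\mathfrak M_n^{-2e}$;
2. $H^i(M_n)\to H^i(T)$ is injective;
3. the class $\omega=c_2(H)|_T$ is ample.

By (F2) and Lemma 2.2, the loci excluded in (1) have codimension greater than $D$. Here we use that automorphism groups of semistable sheaves have dimension at most $r^2$, so passing to the coarse space changes the bound only by a constant. Bertini's theorem gives (1).

Assertion (2) follows from (2.1) and the Lefschetz theorem for general linear sections of smooth quasi-projective varieties [GMac, II.1.2], since $i<D$.

For (3), Lemma 2.2 and (F3) show that the sheaves with $\operatorname{length}(E^{\vee\vee}/E)=\ell$ form a subset of $M_n$ of dimension at most
$$\dim M_{n-\ell}+(r+1)\ell\le d_n+A-(r-1)\ell .$$
So $T$ only meets these subsets for $\ell\le D+A$. Likewise, pairs of distinct such sheaves with isomorphic double duals form a constructible set of dimension at most $d_n+2D+A$. Containing two given distinct points imposes $2(d_n-D)$ conditions on the linear space. For $n\ge A(i+1)$ this number exceeds $d_n+2D+A$. Hence distinct points of $T$ have non-isomorphic double duals. By (F4), $T$ maps finitely to the Donaldson–Uhlenbeck space, which proves (3).

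**Step 3: null sets.** Call a complete closed subset $\Sigma\subset M_n$ *null* if $\alpha|_\Sigma=0$. We claim:

$(*)$ *If $S$ is a projective scheme and $f:S\to M_n$ is a morphism, then $f^*\alpha=0$ if and only if $f(S)$ is null.*

By (2), the mixed Hodge structure $H^i(M_n)$ is pure of weight $i$. So is its image in $H^i(f(S))$. On the other hand, the kernel of $H^i(f(S))\to H^i(S)$ has weights $<i$ [De, 8.2.5]. These two subspaces meet in zero, which proves $(*)$.

Closed subsets of null sets are null. Applying $(*)$ to a disjoint union shows that finite unions of null sets are null. Finally, every complete closed subset of $M_n\setminus M_n^\circ$ is null: apply $(*)$ to its preimage in the coarse space of $\mathcal Z_n$, where $\alpha$ vanishes.

**Step 4: elementary transformations.** Call a torsion-free sheaf $F$ of rank $r$ *$e$-stable* if every subsheaf of rank strictly between $0$ and $r$ has slope $<\mu(F)-e$.

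A *$\beta$-family* is a reduced projective scheme $S$ together with an exact sequence
$$0\to\mathcal F\to\mathcal E\to\mathcal Q\to0$$
of $S$-flat sheaves on $S\times X$, such that:

- $\mathcal Q$ is an $\mathcal O_{S\times C}$-module whose fibres have rank one and degree $\beta$ on $C$;
- every $E_s$ lies in $\mathfrak M_n$, and every $F_s$ is $e$-stable.

Then every $E_s$ is slope stable. Indeed, for $G\subset E_s$ of intermediate rank,
$$\mu(G)\le\mu(G\cap F_s)+e<\mu(F_s)<\mu(E_s).$$
So a $\beta$-family defines a morphism $S\to M_n$.

*Claim: for every integer $\beta\le\beta_0$, the image of every $\beta$-family is null.*

We use ascending induction on $\beta$. Since $\mathcal M_n$ is bounded, $\beta$-families are empty for $\beta\ll0$.

Given a $\beta$-family, put $\mathcal G=\mathcal F(C)/\mathcal F$. This is an $S$-flat family of sheaves on $C$ of rank $r$ and degree $L\cdot C+(r-1)C^2$. Let $Y\to S$ be the reduced relative Quot scheme of subsheaves $B\subset G_s$ of rank one and degree $\beta$.

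For $y=(s,B)\in Y$, let $\widetilde E_y\subset F_s(C)$ be the preimage of $B$. The sheaf $\widetilde E_y$ is torsion-free, and it has the same determinant and Euler characteristic as $E_s$. The sequences
$$0\to F_s\to\widetilde E_y\to B\to0$$
therefore make $Y$ a $\beta$-family. The inclusion $\mathcal E\subset\mathcal F(C)$ defines a section $S\to Y$ that recovers the original family. So it suffices to prove that $\alpha$ pulls back to zero on $Y$.

Fix $x\in C$. Let $Y^\circ\subset Y$ be the open set where $G_s$ and $G_s/B$ are locally free at $x$. By Lemma 4.2 and (4.1), the fibres of $Y^\circ\to S$ have no compactly supported cohomology in degrees $\le i$. Hence $H^i_c(Y^\circ)=0$, and
$$H^i(Y)\to H^i(Y\setminus Y^\circ)\quad\text{is injective.}\tag{4.2}$$

Let $Y_1\subset Y$ be the closed set where $\widetilde E_y$ is not locally free. Let $Y_2\subset Y$ be the closed set where $B$ has torsion on $C$. Outside $Y_1\cup Y_2$, the sheaf $F_s$ is an elementary transformation of a vector bundle along a line bundle on $C$, so it is locally free. There the sheaf
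$$G_s/B\cong\ker(\widetilde E_y|_C\to B)\otimes\mathcal O(C)$$
is also locally free on $C$. Thus $Y\setminus Y^\circ\subset Y_1\cup Y_2$.

The image of $Y_1$ in $M_n$ is null by Step 3.

To treat $Y_2$, let $Y'\to Y$ be the reduced relative Quot scheme of quotients $B\to B'$ of rank one and degree $\beta-1$. Its image in $Y$ is $Y_2$. The kernel of $\widetilde E_y\to B'$ contains $F_s$ with colength one, so it is again $e$-stable. Thus $Y'$ is a $(\beta-1)$-family with the same image in $M_n$ as $Y_2$. By induction this image is null.

By Step 3, the image of $Y_1\cup Y_2$ is null. So $\alpha$ vanishes on $Y\setminus Y^\circ$, and by (4.2) it vanishes on $Y$. This proves the claim.

**Step 5: hard Lefschetz.** Let $U\subset T$ be the open set where $E$ is locally free and $E|_C$ is stable. We show that $T\setminus U$ is null.

Choose a finite surjective cover $T'\to T$ that carries a universal sheaf. Consider the reduced relative Quot scheme over $T'$ of quotients $E|_C\to B$ of rank one and degree $\beta$. The kernel $F$ of $E\to B$ has slope $\mu(E)-e/r$. Since $E\in\mathfrak M_n^{-2e}$, the sheaf $F$ is $e$-stable. So this Quot scheme is a $\beta$-family. Only finitely many of these families with $\beta\le\beta_0$ are nonempty, and their images are null by Step 4.

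Suppose $E\in T$ is locally free and $E|_C$ is not stable. Then $E|_C$ has a quotient bundle of some rank $\rho$ with $1\le\rho\le r-1$ and slope at most $L\cdot C/r$. By the theorem of Mukai and Sakai [MS], a bundle of rank $\rho$ and slope $\mu$ on $C$ has a quotient line bundle of degree at most $\mu+(1-1/\rho)g$. So $E|_C$ has a quotient line bundle of degree at most $\beta_0$, and $E$ lies in one of the images above. The remaining points of $T\setminus U$ form the null set $T\setminus M_n^\circ$. Hence $T\setminus U$ is null.

It follows that $\alpha|_T$ comes from $H^i_c(U)$. On $U$, the class $m\omega=\int_Cc_2(\mathcal E|_{U\times C})$ is pulled back from the moduli space of stable bundles on $C$ with determinant $L|_C$. That space has dimension $(r^2-1)(g-1)<r^2g$. Therefore $\omega^{r^2g}|_U=0$, and so
$$\alpha|_T\cdot\omega^{r^2g}=0 .$$
Since $\omega$ is ample and $\dim T=i+r^2g$, the hard Lefschetz theorem gives $\alpha|_T=0$. By (2), $\alpha=0$. ∎

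## 5. Proof of Theorem 1.1

The following proposition starts the induction.

**Proposition 5.1.** *Let $n_1\ge i+1$. There is $b$ with $1\le b\le An_1$ such that, for all $n\le n_1$ and $j\le i$, the image of $H^j(\mathfrak M_n^b)\to H^j(\mathcal M_n)$ consists of tautological classes.*

*Proof.* We first check that every $E\in\mathcal M_n$ is $(n_1+A)$-regular. By the Grauert–Mülich theorem [HL, §3.1], the restriction of $E$ to a general curve in $|H|$ has Harder–Narasimhan slopes bounded by a constant. So there is a constant $a$ such that this restriction is $a$-regular and $H^2(E(t))=0$ for $t\ge a-2$. By (F1) and Riemann–Roch, $h^1(E(a))\le n+A$. By Mumford's argument [Mu, Lecture 14], $h^1(E(t))$ decreases strictly for $t\ge a$ until it is zero. This gives the regularity bound.

Let $k\ge1$ be an integer, to be chosen below, and let $m$ be the regularity bound plus $k$. Then $H^0(E(m))$ surjects onto the sum of the fibres of $E(m)$ at any $k$ distinct points. Let $\mathcal V\to\mathcal M_n$ be the vector bundle with fibres
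$$\mathcal V_E=\operatorname{Hom}(\mathcal O(-m)^{\oplus(r-1)},E).$$
Let $\mathcal V^\circ\subset\mathcal V$ be the open substack of injective maps with torsion-free cokernel.

We show that $\mathcal V_E\setminus\mathcal V_E^\circ$ has codimension at least $k$. If a map $s\in\mathcal V_E$ has rank $r-1$ outside a finite set, it is injective and its cokernel is locally free outside a finite set. The cokernel has no subsheaf of finite length, because $\operatorname{Ext}^1(\mathbb C_x,\mathcal O_X)=0$. So every $s\notin\mathcal V_E^\circ$ drops rank along a curve.

Now consider tuples $(s,y_1,\dots,y_k)$, where the $y_l$ are distinct points at which $E$ is locally free and $s$ drops rank. Dropping rank at a given point has codimension two, so these tuples form a variety of dimension $\dim\mathcal V_E$. Its fibre over any $s\notin\mathcal V_E^\circ$ has dimension at least $k$. This gives the codimension bound.

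Since $\dim\mathcal M_n\le d_n+A$, Lemma 2.1(a) shows that for a suitable $k\le i+A$,
$$H^j(\mathcal M_n)\cong H^j(\mathcal V)\cong H^j(\mathcal V^\circ)\qquad(j\le i).\tag{5.1}$$

Over $\mathcal V^\circ$ we have a family of extensions
$$0\to\mathcal O(-m)^{\oplus(r-1)}\to E\to I_Z\otimes L((r-1)m)\to0,$$
where $Z\in X^{[N]}$ and $N$ is determined by $n$ and $m$. Every extension of this shape lies in $\mathfrak M_n^b$ for some $b\le Am\le An_1$ that does not depend on $n$. Pushing out by multiplication by $t\in\mathbb A^1$ on the first term gives a morphism
$$\mathcal V^\circ\times\mathbb A^1\to\mathfrak M_n^b .$$
At $t=1$ it is the projection to $\mathcal M_n$. At $t=0$ it factors through a split family $X^{[N]}\to\mathfrak M_n^b$ of the form (2.2).

Let $\alpha\in H^j(\mathfrak M_n^b)$. The tautological map of (2.2) is surjective, so there is $\lambda\in\Lambda^j$ such that $\alpha-\lambda$ vanishes on $X^{[N]}$. By homotopy invariance, $\alpha-\lambda$ vanishes on $\mathcal V^\circ\times\{1\}$. By (5.1), it vanishes on $\mathcal M_n$. ∎

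*Proof of Theorem 1.1(a).* Fix $i$. Choose $n_1$ with $i+1\le n_1\le A(i+1)$ such that, for $n>n_1$, the maps $\pi^*$, $\Psi_1$ and $\Psi_2$ are injective in degrees $\le i$. This is possible by Theorem 4.1 and Lemma 3.2. Fix $b$ as in Proposition 5.1. Write
$$\widehat H^j(\mathcal M_n)=\operatorname{im}\bigl(H^j(\mathfrak M_n^b)\to H^j(\mathcal M_n)\bigr),\qquad \widehat H^j(\mathcal Z_n)=\operatorname{im}\bigl(H^j(\mathfrak Z_n^b)\to H^j(\mathcal Z_n)\bigr).$$

We prove by induction on $n$ that $\widehat H^j(\mathcal M_n)$ is tautological for all $j\le i$. For $n\le n_1$ this is Proposition 5.1. Let $n>n_1$.

The isomorphism of Lemma 3.1 is compatible with restriction to open substacks. So for every $l$,
$$\widehat H^j(\mathcal Z_{l+1})\cong\bigl(\widehat H^*(\mathcal M_l)\otimes W\bigr)^j\oplus\widehat H^{j-2r}(\mathcal Z_l).$$
Iterating this and using the inductive hypothesis, we get
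$$\dim\widehat H^j(\mathcal Z_n)\le\sum_{s\ge0}\dim(\Lambda\otimes W)^{j-2rs}=\dim(\Lambda\otimes V)^j .$$
On the other hand, $\Psi_1$ maps $(\Lambda\otimes V)^j$ injectively into $\widehat H^j(\mathcal Z_n)$. It is therefore onto.

Let $\alpha\in\widehat H^j(\mathcal M_n)$. Then $\pi^*\alpha\in\widehat H^j(\mathcal Z_n)$, so we can write
$$\pi^*\alpha=\Psi_1\Bigl(\sum_s\lambda_s\otimes v_s\Bigr),$$
where $v_0=1,v_1,v_2,\dots$ is a homogeneous basis of $V$. The two pullbacks of $\pi^*\alpha$ to $\mathcal Z_n^{(2)}$ agree. Hence
$$\Psi_2\Bigl(\sum_s\lambda_s\otimes(v_s\otimes1-1\otimes v_s)\Bigr)=0 .$$
Injectivity of $\Psi_2$ gives $\lambda_s=0$ for $s\neq0$. Thus $\pi^*\alpha=\pi^*\lambda_0$, and Theorem 4.1 gives $\alpha=\lambda_0$. This completes the induction.

Finally, $b\le A(i+1)$. So for $n\ge A(i+1)^2$, Corollary 2.3 gives $\widehat H^i(\mathcal M_n)=H^i(\mathcal M_n)$. The tautological map is then surjective in degree $i$, and it is injective by Proposition 2.4. ∎

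*Proof of (b).* Corollary 2.3 with $b=1$ covers $M_n^s$ and the two stacks, and (F5) covers $X^{[n]}$. Removing a closed set of codimension $>i$ does not change $IH^i$. Hence $IH^i(\overline M_n)$ is the $i$-th cohomology group of the smooth locus of $M_n$, and (2.1) applies. ∎

*Proof of (c).* The map $(E,N)\mapsto E\otimes N$ exhibits the moduli space with fixed $c_1$ as the quotient of $\overline M_n\times\operatorname{Pic}^0X$ by a free action of the finite group $(\operatorname{Pic}^0X)[r]$. It preserves the stable loci. This group acts trivially on $H^*(\operatorname{Pic}^0X)$. It also fixes all tautological classes, since torsion line bundles have zero rational Chern class. So (c) follows from (a), (b) and the Künneth formula. ∎

**Remark 5.2 (uniformity in the polarization).** The constant in (a) can be chosen uniformly for all polarizations $H'$ in a compact convex subset of the ample cone containing $H$.

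Indeed, a sheaf that is slope stable for exactly one of $H,H'$ is strictly slope semistable for some rational $H''$ between them [HL, §4.C]. The proof of Lemma 2.2 bounds the dimension of the stack of such sheaves by $(2r-1)n+A$, provided its two inputs are uniform in $H''$. The Hodge index estimate is uniform by compactness. The other input is a bound on $h^0$ of $H''$-semistable sheaves of bounded rank and slope. The subsheaf generated by global sections has effective determinant of bounded $H''$-degree, hence of bounded $H$-degree. Being globally generated, it then has bounded $\mu_{\max}$ with respect to $H$, so (F1) gives a uniform bound. By Lemma 2.1(a), the two stable loci have the same cohomology in degrees $\le n-A$.

**Remark 5.3 (strictly semistable points).** Let $X=\mathbb P^1\times\mathbb P^1$, $H=\mathcal O(1,1)$, $r=2$ and $L=\mathcal O_X$, and let $n$ be large and even. Let $p$ be the map from the Gieseker semistable stack to $\overline M_n$. By Luna's slice theorem, the stalks of $R^1p_*\mathbb Q$ are of the form $H^1(BG)=0$. So $H^2(\overline M_n)$ injects into $\Lambda^2\cong\mathbb Q^3$.

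Classes in the image vanish on $B\mathrm{Aut}(E)$ for the polystable sheaf $E=I_Z(1,-1)\oplus I_Z(-1,1)$, where $Z$ has length $n/2-1$. The class $c_2(\gamma)$, for $\gamma$ a ruling, does not vanish there. Hence $b_2(\overline M_n)\le2$, whereas $b_2(X^{[n]})=3$.

## 6. Vector bundles: proof of Theorem 1.2

### 6.1. An alternating spectral sequence

We use a version of the image-computing spectral sequence of Goryunov and Mond [GMo]. A superscript $\rm sgn$ denotes the sign-isotypic part for a symmetric group.

On $\mathcal M_n$, represent $\mathcal K=R\pi_*\mathbb Q$ by a complex of sheaves in nonnegative degrees, with unit $u:\mathbb Q\to\mathcal K$. Form the double complex
$$\mathbb Q\xrightarrow{\,u\,}\mathcal K\xrightarrow{\,u\wedge\,}\textstyle\bigwedge^2\mathcal K\xrightarrow{\,u\wedge\,}\bigwedge^3\mathcal K\to\cdots .$$
At a locally free sheaf, $\mathcal K$ is acyclic, so the total complex has stalk $\mathbb Q$. At any other point, $u$ splits on the stalk, and contraction with a splitting shows that the total complex is acyclic. So the total complex is the extension by zero of the constant sheaf on the locally free locus.

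By the Künneth formula,
$$H_c^*(\mathcal M_n,\textstyle\bigwedge^a\mathcal K)=H_c^*(\mathcal Z_n^{(a)})^{\rm sgn}.$$
Taking duals, we obtain a spectral sequence
$$E^1_{a,j}=H_j^{BM}(\mathcal Z_n^{(a)})^{\rm sgn}\ \Longrightarrow\ H^{BM}_{a+j}(M_n^\circ).\tag{6.1}$$
Up to nonzero scalars, $d^1$ is pushforward along the map that forgets the last factor. The edge map is restriction from $M_n$ to $M_n^\circ$.

Put
$$\mathsf H_a^k(n)=H^{BM}_{2d_n-2a(r-1)-k}(\mathcal Z_n^{(a)})^{\rm sgn},\qquad h_a(n)=\sum_{k\in\mathbb Z}\dim\mathsf H_a^k(n)\,z^k .$$
The term $\mathsf H_a^k(n)$ contributes to $H^{BM}_{2d_n-i}(M_n^\circ)$ for $i=k+a(2r-3)$. We call this number its *total codegree*.

### 6.2. The size of the first page

**Lemma 6.1.** *For $a\ge1$ and all $n$,*
$$h_a(n)=\sum_{a'=0}^az^{2ra'}\,P\bigl(\textstyle\bigwedge^{a-a'}W\bigr)\,h_{a'}(n-a).$$

*Proof.* We begin with linear algebra. Let $U$ be a vector space of dimension $\nu$, and let $I\subset\mathbb P(U)^a$ be the open set of linearly independent tuples of lines. We claim that
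$$H_c^*(I)^{\rm sgn}\to H^*(\mathbb P(U)^a)^{\rm sgn}\quad\text{is an isomorphism.}\tag{6.2}$$
The right side has dimension $\binom\nu a$, and both sides vanish for $a>\nu$.

Let $a\le\nu$. Choosing the lines one at a time and using Leray–Hirsch, we see that $H^*(\mathbb P(U)^a)\to H^*(I)$ is onto, and that $H^*(I)$ is even of total dimension $\nu!/(\nu-a)!$. The group $S_a$ acts freely on $I$. So $H^*(I)^{\rm sgn}$ is the cohomology of a rank one local system on $I/S_a$, and it has dimension $\chi(I)/a!=\binom\nu a$. Restriction to $I$ is therefore an isomorphism on sign parts. Poincaré duality gives (6.2).

A point of $\mathcal Z_n^{(a)}$ is a sheaf $E\in\mathcal M_n$ with length one subsheaves $\sigma_1,\dots,\sigma_a\subset E^{\vee\vee}/E$. These define an extension
$$0\to E\to E'\to\textstyle\bigoplus_s\sigma_s\to0 .$$
Let $\mathcal D\subset\mathcal Z_n^{(a)}$ be the open substack where $E'$ is torsion-free. Equivalently, the sum of the $\sigma_s$ in $E^{\vee\vee}/E$ is direct.

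Let $\mathcal Y$ be the $a$-th fibre power of $\pi':\mathcal Z_{n-a+1}\to\mathcal M_{n-a}$. A point of $\mathcal Y$ is a sheaf $E'\in\mathcal M_{n-a}$ with length one quotients $\sigma_1,\dots,\sigma_a$. The extension above identifies $\mathcal D$, equivariantly, with the open substack of $\mathcal Y$ where $E'\to\bigoplus\sigma_s$ is onto. The inverse takes the kernel.

Consider the fibres of the proper maps
$$\mathcal Z_n^{(a)}\to\mathcal M_n\times\operatorname{Sym}^aX,\qquad\mathcal Y\to\mathcal M_{n-a}\times\operatorname{Sym}^aX .$$
Over a cycle $\sum a_xx$, each fibre is the $S_a$-space induced from a product $\prod_x\mathbb P(U_x)^{a_x}$. In both cases $\mathcal D$ is defined in the fibre by linear independence at each $x$. By (6.2) and base change,
$$H_c^*(\mathcal Z_n^{(a)})^{\rm sgn}\cong H_c^*(\mathcal D)^{\rm sgn}\cong H_c^*(\mathcal Y)^{\rm sgn}=H_c^*\bigl(\mathcal M_{n-a},\textstyle\bigwedge^aR\pi'_*\mathbb Q\bigr).$$
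By Lemma 3.1, the last group is
$$\bigoplus_{a'=0}^a\textstyle\bigwedge^{a-a'}W\otimes H_c^*(\mathcal Z_{n-a}^{(a')})^{\rm sgn}[-2ra'].$$
The formula follows on using $d_n-d_{n-a}=2ra$ and $\dim W^j=\dim W^{2r+2-j}$. ∎

**Corollary 6.2.** *(a) There is a constant $A_0$ such that $\mathsf H_a^k(n)=0$ for all $a,n$ and all $k<-A_0$.*

*(b) Let $K\ge0$. If $a\le K$ and $n\ge A(K+1)^2$, then $\dim\mathsf H_a^k(n)=\dim(\Lambda\otimes\bigwedge^aV)^k$ for all integers $k\le K$.*

*Proof.* (a) For $a=0$ this follows from $\dim\mathcal M_n\le d_n+A$. For $a\ge1$ it follows, with the same constant, from Lemma 6.1 by induction on $n$. The induction starts because $\mathcal M_n$ is empty for $n\ll0$.

(b) Put $\epsilon_a(n)=h_a(n)-P(\Lambda\otimes\bigwedge^aV)$. By Theorem 1.1, (F2) and (2.1), we have $\epsilon_0(l)=O(z^{K+1})$ for $l\ge A(K+1)^2$. Since $V\cong W\oplus\eta^rV$, the series $\epsilon_a(n)$ satisfy the recursion of Lemma 6.1.

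Iterating the recursion expresses $\epsilon_a(n)$ as a combination, with polynomial coefficients, of terms
$$z^{2r(a_1+\dots+a_s)}\,\epsilon_{a_s}(n-a-a_1-\dots-a_{s-1}).$$
Stop as soon as $a_1+\dots+a_s>K+A_0$ or $a_s=0$. Terms of the first kind are $O(z^{K+1})$ by (a). The remaining terms involve $\epsilon_0(l)$ with $l\ge n-2K-A_0$, so they are also $O(z^{K+1})$. ∎

### 6.3. The first page is a Koszul complex

Cap the product of the $a$ localized Euler classes of §3 with the fundamental class of the $a$-th fibre power of $\mathbb P(\mathcal P_1)\to\mathcal M_n$. This gives an $S_a$-invariant class
$$[\mathcal Z_n^{(a)}]^{\rm vir}\in H^{BM}_{2d_n-2a(r-1)}(\mathcal Z_n^{(a)}).$$
By the definition of $\pi_!$, forgetting the last factor pushes $\theta\cap[\mathcal Z_n^{(a)}]^{\rm vir}$ forward to $\pi_!(\theta)\cap[\mathcal Z_n^{(a-1)}]^{\rm vir}$. Therefore the maps
$$\bigl(\Lambda\otimes\textstyle\bigwedge^aV\bigr)^k\to\mathsf H_a^k(n),\qquad u\mapsto\Psi_a(u)\cap[\mathcal Z_n^{(a)}]^{\rm vir}\tag{6.3}$$
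carry the Koszul differential of $\kappa:V\to\Lambda$ to $d^1$, up to nonzero scalars.

Let $K=i+1+A_0$ and $n\ge A(K+1)^2$. For $a,k\le K$, the map (6.3) is injective. Indeed, let $u\ne0$, cap its image with the class $w$ of Lemma 3.2, and push forward to $\mathcal M_n$. The result is $\lambda\cap[\mathcal M_n]$ for a nonzero $\lambda\in\Lambda$ of degree at most $A(K+1)^2$. After enlarging the constant in the bound on $n$, this is nonzero by Proposition 2.4 and (2.1). By Corollary 6.2(b), the map (6.3) is then bijective.

By Corollary 6.2(a), every nonzero term of total codegree $\le i+1$, on either side of (6.3), has $a,k\le K$. So in total codegree $\le i+1$, the first page of (6.1) is the Koszul complex $\Lambda\otimes\bigwedge^\bullet V$. By (3.2), the homology of that complex is concentrated in $a=0$, where it equals $\Lambda/(\kappa V)\cong\Lambda_r$.

Thus in total codegree $\le i$, the second page is concentrated in the column $a=0$ and equals $\Lambda_r$. Higher differentials lower $a$ and raise the total codegree by one, so none of them affects these terms. The edge map therefore gives
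$$\Lambda_r^i\cong H^{BM}_{2d_n-i}(M_n^\circ)\cong H^i(M_n^\circ),$$
where the last isomorphism is (2.1). By construction this is the tautological map. This proves the first assertion of Theorem 1.2.

For the second assertion, let $\mathcal G$ be the group of gauge transformations of determinant one. Reducible connections have infinite codimension, and $\mathcal G$ acts on irreducible connections with stabilizer $\mu_r$. Hence $H^*(\mathcal B_n^*)=H^*(B\mathcal G)$. By Thom's theorem on mapping spaces, this ring is freely generated by the positive degree Künneth components of $c_2,\dots,c_r$ of the universal bundle (see [AB, §2] and [DK, §5.1]). That is, $H^*(\mathcal B_n^*)=\Lambda_r$, and restriction to $M_n^\circ$ is the tautological map. The second assertion follows from the first by duality. ∎

## References

[AB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. Roy. Soc. London A 308 (1983).

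[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of algebraic curves I*, Springer, 1985.

[AJ] M. Atiyah, J. Jones, *Topological aspects of Yang–Mills theory*, Comm. Math. Phys. 61 (1978).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BGR] E. Ballico, E. Gasparim, F. Rubilar, *25 open questions about vector bundles and their moduli*, arXiv:2106.06434.

[BHMM] C. Boyer, J. Hurtubise, B. Mann, R. Milgram, *The topology of instanton moduli spaces I: the Atiyah–Jones conjecture*, Ann. of Math. 137 (1993).

[CW] I. Coskun, M. Woolf, *The stable cohomology of moduli spaces of sheaves on surfaces*, J. Differential Geom. 121 (2022).

[De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).

[DK] S. Donaldson, P. Kronheimer, *The geometry of four-manifolds*, Oxford, 1990.

[Ga] E. Gasparim, *The Atiyah–Jones conjecture for rational surfaces*, Adv. Math. 218 (2008).

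[GL] D. Gieseker, J. Li, *Moduli of high rank vector bundles over surfaces*, J. Amer. Math. Soc. 9 (1996).

[GMac] M. Goresky, R. MacPherson, *Stratified Morse theory*, Springer, 1988.

[GMo] V. Goryunov, D. Mond, *Vanishing cohomology of singularities of mappings*, Compositio Math. 89 (1993).

[Gö] L. Göttsche, *The Betti numbers of the Hilbert scheme of points on a smooth projective surface*, Math. Ann. 286 (1990).

[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge, 2010.

[HM] J. Hurtubise, R. Milgram, *The Atiyah–Jones conjecture for ruled surfaces*, J. reine angew. Math. 466 (1995).

[Ji] Q. Jiang, *On the Chow theory of projectivizations*, J. Inst. Math. Jussieu 22 (2023).

[Li1] J. Li, *Algebraic geometric interpretation of Donaldson's polynomial invariants*, J. Differential Geom. 37 (1993).

[Li2] J. Li, *The first two Betti numbers of the moduli spaces of vector bundles on surfaces*, Comm. Anal. Geom. 5 (1997).

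[LQW] W.-P. Li, Z. Qin, W. Wang, *Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces*, Math. Ann. 324 (2002).

[Man] S. Mandal, *On the stabilization of the Betti numbers of the moduli space of sheaves on $\mathbb P^2$*, arXiv:1908.09977.

[Mar] E. Markman, *Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces*, Adv. Math. 208 (2007).

[Mo] S. Mozgovoy, *Invariants of moduli spaces of stable sheaves on ruled surfaces*, arXiv:1302.4134.

[MS] S. Mukai, F. Sakai, *Maximal subbundles of vector bundles on a curve*, Manuscripta Math. 52 (1985).

[Mu] D. Mumford, *Lectures on curves on an algebraic surface*, Princeton, 1966.

[Ne] A. Neguț, *Shuffle algebras associated to surfaces*, Selecta Math. 25 (2019).

[OG] K. O'Grady, *Moduli of vector bundles on projective surfaces: some basic results*, Invent. Math. 123 (1996).

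[Pi] A. Piskunov, *Topology and geometry of moduli spaces of semistable sheaves on bielliptic surfaces*, arXiv:2607.18918.

[Ta] C. Taubes, *The stable topology of self-dual moduli spaces*, J. Differential Geom. 29 (1989).

[Y1] K. Yoshioka, *The Betti numbers of the moduli space of stable sheaves of rank 2 on a ruled surface*, Math. Ann. 302 (1995).

[Y2] K. Yoshioka, *Moduli spaces of stable sheaves on abelian surfaces*, Math. Ann. 321 (2001).
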